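\documentclass[11pt]{amsproc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\bH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\hh}{\widehat h}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{question*}{Question}
\newtheorem*{remark*}{Remark}
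\numberwithin{equation}{subsection}

\title{Arithmetic Groups and a Polynomial Height Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Breuillard's height gap theorem is the non-abelian counterpart of Lehmer's conjecture. We prove that its constant is polynomial in the dimension for all neat groups, and for all other groups apart from finitely many exceptional semisimple quotients in each dimension. We deduce unconditional substitutes for Margulis' conjecture which are almost independent of the ambient group. For instance, every closed arithmetic hyperbolic $n$-manifold has Margulis number at least $c(\log n)^{-3}$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Margulis' conjecture and the arithmetic Margulis lemma}

Let $G$ be a connected semisimple real Lie group with trivial center and no compact factors. A point $x$ of its symmetric space determines an inner product on $\Lie(G)$. We measure how far $g\in G$ moves $x$ by
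\[
m_x(g)=\sum_i\log^+\sigma_i(\Ad g),
\]
where the $\sigma_i$ are the singular values. By Weyl's inequality, $m_x(g)$ is at least the logarithm of the Mahler measure of the characteristic polynomial of $\Ad g$. For arithmetic lattices, the conjecture made in \cite[IX, (4.21)]{Mar91} can be put as follows.

\begin{conjecture*}[Margulis]
There is $\varepsilon_G>0$ such that, in any irreducible cocompact arithmetic lattice of $G$, every element $\gamma$ with $m_x(\gamma)\le\varepsilon_G$ has finite order.
\end{conjecture*}

Pham and Thilmany \cite{PT20} showed that this conjecture, for all $G$, is equivalent to a weak form of Lehmer's conjecture. The full Lehmer conjecture would make $\varepsilon_G$ independent of $G$. Both are open. In applications they can often be replaced by the following theorem \cite[Theorem 3.1]{FHR22}.

\begin{theorem*}[Fr\c{a}czyk--Hurtado--Raimbault]
There is $\varepsilon_G>0$ such that, in any irreducible arithmetic lattice of $G$ with trace field $k$, the elements $\gamma$ with $m_x(\gamma)\le\varepsilon_G[k:\Q]$ generate a virtually nilpotent group.
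\end{theorem*}

This paper is about how much of the uniformity in $G$ predicted by Lehmer's conjecture can be proved. The answer is governed by the constant in the height gap theorem.

\subsection{The height gap theorem and Breuillard's question}

By a \emph{symmetric set} we mean a finite subset $F$ of a group with $1\in F=F^{-1}$. Let $F\subset\GL_n(K)$ be a symmetric set, with $K$ a number field. Its \emph{normalized height} is
\[
\hh(F)=\sum_v\frac{[K_v:\Q_v]}{[K:\Q]}\log R_v(F),
\qquad R_v(F)=\lim_{j\to\infty}\ \max_{g\in F^j}\|g\|_v^{1/j},
\]
where $v$ runs over the places of $K$. It does not depend on $K$, and $\hh(F^j)=j\,\hh(F)$.

\begin{theorem*}[Breuillard \cite{Bre11}]
There is $\varepsilon_n>0$ such that $\hh(F)\ge\varepsilon_n$ whenever $F\subset\GL_n(\Qb)$ generates a group which is not virtually solvable.
\end{theorem*}

\begin{question*}[Breuillard, see {\cite[\S4]{CHL21}}]
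Can $1/\varepsilon_n$ be bounded by a polynomial in $n$?
\end{question*}

\subsection{Main results}\label{main}

Let $\bH$ be the Zariski closure of $\langle F\rangle$ and put $\s(F)=\Lie(\bH/\Rad\bH)$. This semisimple Lie algebra is zero exactly when $\langle F\rangle$ is virtually solvable, and $\langle F\rangle$ acts on it completely reducibly. We call $\gamma\in\langle F\rangle$ \emph{essential} if its action on $\s(F)$ either has an eigenvalue which is not a root of unity, or is unipotent and non-trivial.

A semisimple element of infinite order modulo $\Rad\bH$ is essential. Recall that a linear group is \emph{neat} if the eigenvalues of each element generate a torsion-free group, and that finitely generated subgroups of $\GL_n(\C)$ are virtually neat. In a neat group, every element acting non-trivially on $\s(F)$ is essential. So if $\langle F\rangle$ is neat and not virtually solvable, then $F$ contains an essential element.

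\begin{theorem}\label{A}
If a symmetric set $F\subset\GL_n(\Qb)$ contains an essential element, then
\[
\hh(F)\ge\frac1{5000\,n^5\log n}.
\]
\end{theorem}

The optimal exponent lies between $1$ and $5$ (see \S\ref{end}). With no hypothesis on $F$, we obtain the following.

\begin{theorem}\label{B}
For each $n$ there is a finite list of finite sets of matrices with the following property. If $F\subset\GL_n(\Qb)$ is a symmetric set and $\langle F\rangle$ is not virtually solvable, then either
\[
\hh(F)\ge\frac1{15000\,n^9\log n},
\]
or the image of $F$ in $\GL(\s(F))$, written in a suitable basis, belongs to the list and generates a group whose traces lie in a cyclotomic field.
\end{theorem}

We do not know whether the list can be made empty by raising the exponent, so Breuillard's question is not completely settled. What remains is equivalent to a question about word lengths in which heights do not appear (Proposition \ref{equiv}).

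Nor do we prove Margulis' conjecture. However, if one allows an abelian group in its conclusion, then for neat lattices it holds with almost the uniformity that Lehmer's conjecture would give.

\begin{theorem}\label{C}
There is an absolute constant $c>0$ with the following property. Let $n=\dim G$, let $\Gamma\subset G$ be an irreducible cocompact arithmetic lattice whose trace field has degree $d$, and let $x$ be any point of the symmetric space.
\begin{enumerate}
\item[(a)] If $\Gamma$ is neat, the elements $\gamma\in\Gamma$ with
\[
m_x(\gamma)\le c\,\max\Big\{\frac1{(\log n)^3},\ \frac d{n^4\log n}\Big\}
\]
generate an abelian group.
\item[(b)] If $d$ is large enough in terms of $n$, the elements $\gamma\in\Gamma$ with $m_x(\gamma)\le c\,d/(n^6\log n)$ generate a virtually abelian group.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{D}
There is an absolute constant $c>0$ such that, for every closed arithmetic hyperbolic manifold $\Gamma\backslash\mathbb H^n$ and every $x\in\mathbb H^n$, the elements of $\Gamma$ which move $x$ by at most $c(\log n)^{-3}$ generate a cyclic group.
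\end{theorem}

Arithmeticity matters here: the Margulis constant for arbitrary discrete groups of isometries of $\mathbb H^n$ is $O(n^{-1/2})$. Our last application concerns growth.

\begin{theorem}\label{E}
There is an absolute constant $C$ such that every symmetric set $F\subset\GL_n(\C)$ containing an essential element satisfies $\lim_j|F^j|^{1/j}\ge1+n^{-C}$.
\end{theorem}

The proof of Theorem \ref{A} is elementary. Suppose that $F$ has small height, and group the eigenvalues of $\gamma\in F$ into classes modulo roots of unity. We show that the spectral projector $P$ of a class is almost integral at the finite places and almost orthogonal at the archimedean ones. The commutator of two orthogonal projectors has norm at most $1/2$. The product formula therefore forces $P$ to commute with all its conjugates, and hence with the identity component $\bH^\circ$.

\subsection{Notation and conventions}

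Throughout, $n\ge2$.
\begin{itemize}
\item The absolute value $|\cdot|_v$ extends the usual or the $p$-adic absolute value of $\Q$.
\item We write $\int f_v=\sum_v\frac{[K_v:\Q_v]}{[K:\Q]}f_v$. The archimedean places have total weight $1$. The product formula reads $\int\log|\alpha|_v=0$ for $\alpha\neq0$, and the Weil height is $h(\alpha)=\int\log^+|\alpha|_v$.
\item $\mathcal M(f)$ is the Mahler measure of a polynomial $f$.
\item $\delta_n=1/(2000\,n^4\log n)$.
\end{itemize}

\section{A short history}

\subsection{Lehmer's conjecture and lattices}

Dobrowolski's theorem \cite{Dob79} gives an absolute constant $c_0>0$ such that every monic $f\in\Z[X]$ with $\mathcal M(f)>1$ satisfies
\begin{equation}\label{dob}
\log\mathcal M(f)\ge c_0\,(\log(3\deg f))^{-3}.
\end{equation}
This controls lattices whose trace field has small degree. The height gap takes over when the degree is large, an idea due to \cite{FHR22}. Theorems \ref{C} and \ref{D} hold because the two ranges now meet at a degree which is polynomial in $\dim G$. For simple groups, Fr\c{a}czyk and Pham \cite{FP22} proved that Margulis' conjecture is equivalent to Lehmer's conjecture for Salem numbers.

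\subsection{The height gap and growth}

Breuillard's proof \cite{Bre11} uses the theorems of Bilu and Zhang on small points of tori. Chen, Hurtado and Lee \cite{CHL21} gave a shorter proof using almost laws in the unitary group. Their constant depends on the length of an almost law, for which they quote a doubly exponential bound, and on the time needed to escape from the corresponding hypersurface. Like these authors, we play archimedean smallness against the product formula, and like Breuillard we use the distribution of eigenvalues of small height. Working with spectral projectors means that we only ever have to escape from linear subspaces.

Uniform exponential growth of linear groups in characteristic zero is due to Eskin, Mozes and Oh \cite{EMO05}. For groups which are not virtually solvable, Breuillard \cite{Bre08} deduced from the height gap a bound depending only on $n$. Grigorchuk and de la Harpe \cite{GH01} had shown that some dependence on $n$ is necessary.

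\subsection{Margulis numbers in high dimension}

The lower bounds for the Margulis constant of $\mathbb H^n$ surveyed by Belolipetsky \cite[\S5]{Bel14} decay at least exponentially in $n$. The upper bound $O(n^{-1/2})$, due to M.~Kapovich, is proved there. Belolipetsky points out that in the arithmetic case Lehmer's conjecture predicts a lower bound independent of $n$. For closed manifolds, Theorem \ref{D} confirms this up to a power of $\log n$.

\section{Heights and adelic norms}

In this section $V$ is a vector space of dimension $n$ over a number field $K$, and $F\subset\GL(V)$ is a symmetric set.

\subsection{Adelic norms}\label{norms}

An \emph{adelic norm} on $V$ is a family of norms on the spaces $V\otimes K_v$. We require that they come from inner products at the archimedean places, are ultrametric at the finite places, and are the sup norm of a fixed basis for almost all $v$. Using operator norms, put
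\[
r_v=\log\max_{g\in F}\|g\|_v\ge0,\qquad r=\int r_v .
\]
We call $r$ the \emph{displacement} of $F$.

Each of these norms has an orthogonal basis. It therefore extends to finite extensions of $K_v$ with the same operator norms, and we may enlarge $K$ freely. Invariant subquotients of $V$, and direct sums of them, inherit adelic norms for which $r_v$ does not increase. On $\End V$ we use the Hilbert--Schmidt norm at archimedean places and the operator norm elsewhere. For the action by conjugation, $r_v$ at most doubles.

\begin{lemma}\label{binet}
For every $\eta>0$ there is an adelic norm with $r\le(2n+1)\hh(F)+\eta$.
\end{lemma}

\begin{proof}
For almost all $v$ the sup norm gives $r_v=0$. At any other place, take $\rho$ slightly larger than $R_v(F)$ and, following \cite{RS60}, put $|x|'=\sup_{j\ge0}\max_{g\in F^j}\rho^{-j}\|gx\|_v$. Then $|gx|'\le\rho|x|'$ for $g\in F$. If $v$ is finite, this norm is ultrametric and we keep it.

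If $v$ is archimedean, we pass to the ellipsoid of inertia. Let $B$ be the unit ball of the dual norm of $|\cdot|'$, and define $\|x\|^2=\int_B|\xi(x)|^2\,d\xi$. For $g\in F$, the transpose $T$ satisfies $T^{\pm1}B\subset\rho B$. The real dimension is at most $2n$, so $|\det_\R T|\ge\rho^{-2n}$. Hence
\[
\|gx\|^2=|\det\nolimits_\R T|^{-1}\int_{TB}|\xi(x)|^2\,d\xi\le\rho^{2n}\rho^{2n+2}\|x\|^2 .\qedhere
\]
\end{proof}

\subsection{A Kronecker lemma}

We often use the following observation. If $F$ acts linearly on a space of dimension $m$, then $F^mx$ and $\langle F\rangle x$ have the same span, because the span of $F^jx$ increases strictly until it is invariant. In particular $F^{n^2}$ spans the algebra $\cA\subset\End V$ generated by $F$.

If $V$ is completely reducible, the form $\tr(XY)$ is non-degenerate on $\cA$. Indeed, its kernel is an ideal consisting of nilpotent elements, and $\cA$ is semisimple.

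\begin{lemma}\label{kron}
Suppose that $V$ is completely reducible. Let $X\in\cA$ satisfy $\|X\|_v\le\frac12e^{t_v}$ at the archimedean places and $\|X\|_v\le e^{t_v}$ at the finite places, where $t_v\ge0$. If $\int t_v+n^2r<\log2$, then $X=0$.
\end{lemma}

\begin{proof}
Let $g\in F^{n^2}$. A non-zero eigenvalue $\beta$ of $Xg$ would satisfy $\int\log|\beta|_v\le-\log2+\int t_v+n^2r<0$, contradicting the product formula. So $\tr(Xg)=0$, and these elements $g$ span $\cA$.
\end{proof}

\subsection{Eigenvalues of short words}\label{bochi}

In \S\ref{remains} and \S\ref{growth} only, we use Breuillard's polynomial form of Bochi's inequality \cite[Theorems 5 and 7]{Bre21}. It states that for any finite set $S$ of $n\times n$ matrices over $K$ and any place $v$, there are $1\le j\le2n^3$ and an eigenvalue $\lambda$ of an element of $S^j$ such that
\[
|\lambda|_v^{1/j}\ge R_v(S)/(2^8n^5)\quad(v\text{ archimedean}),\qquad
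|\lambda|_v^{1/j}=R_v(S)\quad(v\text{ finite}).
\]

\section{Proof of the main theorem}

Put $N=\lceil40n^2\log n\rceil$ and $M_n=N!$. Theorem \ref{A} will follow from the next statement.

\begin{proposition}\label{key}
Suppose that $F\subset\GL_n(K)$ has displacement $r\le\delta_n$ for some adelic norm, and let $\gamma\in F$.
\begin{enumerate}
\item[(i)] Every eigenvalue of $\gamma$ on $\s(F)$ is an $M_n$-th root of unity.
\item[(ii)] If $\gamma$ acts unipotently on $\s(F)$, then it acts trivially.
\end{enumerate}
In particular, $F$ contains no essential element.
\end{proposition}

\subsection{Reduction to the completely reducible case}

Replace $V=K^n$ by the direct sum of its composition factors. This does not increase $r$. It divides $\bH$ by a unipotent normal subgroup, so $\s(F)$ is unchanged. We may thus assume that $V$ is completely reducible. We also assume that $K$ is totally complex and contains the eigenvalues of $\gamma$.

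\subsection{Numbers of small height are rarely close to $1$}

For $\alpha\in K\setminus\{0,1\}$, put
\[
s_v(\alpha)=\log^+\frac1{N|1-\alpha|_v}\quad(v\text{ archimedean}),\qquad
s_v(\alpha)=\log^+\frac1{|1-\alpha|_v}\quad(v\text{ finite}).
\]
The next lemma is a variant of the determinant arguments in \cite{MW94,Dub98}.

\begin{lemma}\label{vander}
If $\alpha^j\ne1$ for $1\le j<N$, then $\displaystyle\int s_v(\alpha)\le\frac{\log N}{N-1}+Nh(\alpha)$.
\end{lemma}

\begin{proof}
The number $\Delta=\det(\alpha^{ij})_{0\le i,j<N}=\prod_{i<j}(\alpha^j-\alpha^i)$ is non-zero. Put $a_v=\max(1,|\alpha|_v)$ and $D_v=|\Delta|_v^{2/(N(N-1))}$.

If $v$ is finite, each factor of $\Delta$ has absolute value at most $a_v^N\min(1,|1-\alpha|_v)$. If $v$ is archimedean, each factor has absolute value at most $a_v^NN|1-\alpha|_v$. Hence $D_v\le a_v^Ne^{-s_v(\alpha)}$, except perhaps when $v$ is archimedean and $s_v(\alpha)=0$. In that case Hadamard's inequality gives
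\[
|\Delta|_v\le\prod_{i=0}^{N-1}\sqrt N\,a_v^{i(N-1)},\qquad\text{so}\qquad D_v\le N^{1/(N-1)}a_v^N .
\]
The lemma now follows from $\int\log D_v=0$.
\end{proof}

\subsection{The projector $P$}

Call two eigenvalues of $\gamma$ \emph{equivalent} if their $M_n$-th powers agree, and suppose that there is more than one class. Let $\lambda_1,\dots,\lambda_p$ be the eigenvalues in one class and $\mu_1,\dots,\mu_q$ the others, listed with multiplicity. Let $P$ be the projector onto the sum of the generalized eigenspaces of the $\lambda_i$, along those of the $\mu_j$. It is a polynomial in $\gamma$, so $P\in\cA$.

The ratios $\alpha_{ij}=\lambda_i/\mu_j$ satisfy the hypothesis of Lemma \ref{vander}. All eigenvalues of $\gamma$ have absolute value in $[e^{-r_v},e^{r_v}]$. Therefore $h(\alpha_{ij})\le2r$ and $|\lambda_i-\mu_j|_v\ge e^{-r_v}|1-\alpha_{ij}|_v$. Put
\[
b_v=\sum_{i,j}\big(s_v(\alpha_{ij})+2Nr_v\big).
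\]
Since $pq\le n^2/4$, Lemma \ref{vander} gives
\begin{equation}\label{bv}
\int b_v\le\frac{n^2\log N}{4(N-1)}+n^2Nr .
\end{equation}

\begin{lemma}\label{proj}
If $v$ is finite, then $\|P\|_v\le e^{b_v}$. If $v$ is archimedean and $P_0$ is the orthogonal projector onto the image of $P$, then $\|P-P_0\|_v\le e^{b_v}-1$.
\end{lemma}

\begin{proof}
Let $v$ be finite, and put $f_1=\prod(X-\lambda_i)$ and $f_2=\prod(X-\mu_j)$. Regarding the roots as variables, the resultant can be written
\[
\prod_{i,j}(\lambda_i-\mu_j)=u_1f_1+u_2f_2\qquad\text{with }u_1,u_2\in\Z[\lambda,\mu,X].
\]
Taking homogeneous components, we may assume that $u_2f_2$ is homogeneous of degree $pq$. Substituting $X=\gamma$ gives $(u_2f_2)(\gamma)=\prod(\lambda_i-\mu_j)\cdot P$. Hence
\[
\|P\|_v\le\prod_{i,j}\frac{e^{r_v}}{|\lambda_i-\mu_j|_v}\le\prod_{i,j}\frac{e^{2r_v}}{|1-\alpha_{ij}|_v}\le e^{b_v}.
\]

Now let $v$ be archimedean. Choose an orthonormal basis in which $\gamma$ is upper triangular, with diagonal $\lambda_1,\dots,\lambda_p,\mu_1,\dots,\mu_q$. Above the diagonal, $\gamma$ has the same entries as $\gamma-(\gamma^*)^{-1}$. By the singular value decomposition, the latter matrix has norm at most $\tau=e^{r_v}-e^{-r_v}$. Thus
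\begin{equation}\label{offdiag}
\text{the off-diagonal entries of $\gamma$ have absolute value at most $\tau$.}
\end{equation}
Write
\[
\gamma=\begin{pmatrix}A&B\\0&D\end{pmatrix},\qquad
P=\begin{pmatrix}1&Y\\0&0\end{pmatrix},\qquad
P_0=\begin{pmatrix}1&0\\0&0\end{pmatrix}.
\]
The relation $\gamma P=P\gamma$ says that $AY-YD=B$, that is,
\[
(\lambda_i-\mu_j)Y_{ij}=B_{ij}-\sum_{k>i}A_{ik}Y_{kj}+\sum_{l<j}Y_{il}D_{lj}.
\]
List the pairs $(i,j)$ in order of increasing $j-i$. The right side involves only earlier entries of $Y$. So $|Y_{ij}|\le\tau|\lambda_i-\mu_j|^{-1}(1+\Sigma)$, where $\Sigma$ is the sum of the absolute values of the earlier entries. By induction,
\[
1+\sum_{i,j}|Y_{ij}|\le\prod_{i,j}\Big(1+\frac\tau{|\lambda_i-\mu_j|}\Big)
\le\prod_{i,j}\Big(1+(e^{2r_v}-1)Ne^{s_v(\alpha_{ij})}\Big)\le e^{b_v}.
\]
The last step uses Bernoulli's inequality $1+N(e^{2r_v}-1)\le e^{2Nr_v}$. Finally, $\|P-P_0\|_v\le\sum|Y_{ij}|$.
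\end{proof}

\subsection{The conjugates of $P$}

\begin{lemma}\label{commute}
The projector $P$ commutes with $\bH^\circ$.
\end{lemma}

\begin{proof}
Let $u\in F^{n^2}$, and put $Q=uPu^{-1}$ and $c_v=2b_v+2n^2r_v$. At finite places, Lemma \ref{proj} gives $\|PQ-QP\|_v\le e^{c_v}$.

Let $v$ be archimedean, and let $U$ be the unitary factor in the polar decomposition of $u$. Then $\|u^{\pm1}-U^{\pm1}\|\le e^{n^2r_v}-1$, and $Q_0=UP_0U^{-1}$ is an orthogonal projector. For matrices with $\|Y_i\|\le1$ one has $\|\prod X_i-\prod Y_i\|\le\prod(1+\|X_i-Y_i\|)-1$. Thus $PQ$ and $QP$ are within $e^{c_v}-1$ of $P_0Q_0$ and $Q_0P_0$ respectively. Since $P_0-\frac12$ and $Q_0-\frac12$ have norm $\frac12$, we have $\|P_0Q_0-Q_0P_0\|\le\frac12$. Hence
\[
\|PQ-QP\|_v\le\tfrac12+2(e^{c_v}-1)\le\tfrac12e^{4c_v}.
\]

We apply Lemma \ref{kron} with $t_v=4c_v$. Note that $N-1\ge39n^2\log n$, that $N\le41n^2\log n\le n^7$, and that $8N+9\le332\,n^2\log n$. By \eqref{bv},
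\[
\int4c_v+n^2r\le\frac{2n^2\log N}{N-1}+(8N+9)n^2r\le\frac{14}{39}+\frac{332}{2000}<\log2 .
\]
Therefore $PQ=QP$.

The matrices $uPu^{-1}$ with $u\in F^{n^2}$ span the same space as all the $\langle F\rangle$-conjugates of $P$. So $P$ commutes with all of these, and hence they commute with one another. They generate a commutative algebra spanned by idempotents. This algebra is normalized by $\langle F\rangle$, and so by $\bH$. The connected group $\bH^\circ$ fixes each of its finitely many idempotents.
\end{proof}

\subsection{End of the proof}\label{end}

\begin{proof}[Proof of Proposition \ref{key}]
(i) Let $V=\bigoplus V_i$ be the decomposition according to the classes of eigenvalues of $\gamma$. Then $\Lie\bH\subset\bigoplus\End V_i$. This is trivial if there is one class, and is Lemma \ref{commute} otherwise. The eigenvalues of $\Ad\gamma$ on $\End V_i$ are ratios of equivalent eigenvalues, so they are $M_n$-th roots of unity.

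(ii) The space $\s(F)$ is a completely reducible subquotient of $\End V$, of dimension $s\le n^2$, on which the elements of $F$ have norm at most $e^{2r_v}$. Let $X=\gamma-1$ on $\s(F)$. At finite places, $\|X\|_v\le e^{2r_v}$. At archimedean places, the argument for \eqref{offdiag} gives $\|X\|_v\le s(e^{4r_v}-1)\le\frac12e^{8sr_v}$. Since $8sr+2s^2r\le10n^4\delta_n<\log2$, Lemma \ref{kron} applied to $\s(F)$ gives $X=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $\hh(F)<1/(5000\,n^5\log n)$, then $(2n+1)\hh(F)<\delta_n$. By Lemma \ref{binet} and Proposition \ref{key}, $F$ contains no essential element.
\end{proof}

\begin{remark*}
No bound better than $O(1/n)$ is possible. Let $n=2q$, $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $B=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. On $(\Z^2)^q$ define
\[
a(x_1,\dots,x_q)=(Ax_q,x_1,\dots,x_{q-1}),\qquad b(x_1,\dots,x_q)=(Bx_1,x_2,\dots,x_q),
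\]
and let $F=\{1,a^{\pm1},b\}$. The matrices $A$ and $BAB$ generate a Zariski dense subgroup of $\mathrm{SL}_2$, and $a^q$ acts on the first block as $A$. So $a$ is essential. Conjugation by $\mathrm{diag}(1,A^{1/q},\dots,A^{(q-1)/q})$ fixes $b$ and gives $a^{\pm1}$ the Euclidean norm $\|A\|^{1/q}$. Thus $\hh(F)\le(2\log3)/n$.
\end{remark*}

\section{The argument for other generating sets}

\subsection{Finiteness of the exceptions}

\begin{lemma}\label{finite}
Fix $s$ and $M$. Consider the symmetric sets $E\subset\GL_s(\Qb)$ which act completely reducibly, and for which all eigenvalues of all elements of $E^{3s^2}$ are $M$-th roots of unity. They form finitely many conjugacy classes. Moreover, the traces of $\langle E\rangle$ lie in the $M$-th cyclotomic field $\Q(\zeta_M)$.
\end{lemma}

\begin{proof}
Choose a basis $g_1=1,g_2,\dots$ of the algebra $\cA$ generated by $E$, with $g_i\in E^{s^2}$. For $f\in E$, the numbers $\tr(g_ig_j)$ and $\tr(fg_ig_j)$ lie in a finite subset of $\Q(\zeta_M)$ depending only on $s$ and $M$. The trace form is non-degenerate, so these numbers determine the matrix of left multiplication by $f$ on $\cA$, and this matrix has entries in $\Q(\zeta_M)$.

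It follows that every element of $\langle E\rangle$ is a $\Q(\zeta_M)$-combination of the $g_i$, which proves the claim about traces. It also follows that there are finitely many pairs $(\cA,E)$ up to isomorphism. A semisimple algebra has finitely many modules of dimension $s$ up to isomorphism, so we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If the inequality fails, then $\hh(F^{3n^4})<1/(5000\,n^5\log n)$. By Lemma \ref{binet}, Proposition \ref{key}(i) applies to $F^{3n^4}$. As $s=\dim\s(F)\le n^2$, the image of $F$ in $\GL(\s(F))$ satisfies the hypothesis of Lemma \ref{finite} with $M=M_n$.
\end{proof}

\subsection{What remains of Breuillard's question}\label{remains}

\begin{proposition}\label{equiv}
Breuillard's question has a positive answer if and only if there is $C$ such that every symmetric set $F\subset\GL_n(\Qb)$ with $\s(F)\ne0$ has an essential word of length at most $n^C$.
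\end{proposition}

\begin{proof}
The condition is sufficient, by Theorem \ref{A} applied to a power of $F$. Conversely, let $E$ be the image of $F$ in $\GL(\s(F))$ and let $s=\dim\s(F)\le n^2$. Suppose that no word of length at most $2s^3k$ is essential. All eigenvalues of these words on $\s(F)$ are then roots of unity. By \S\ref{bochi} with $S=E^k$, we have $R_v(E)=1$ at finite places and $R_v(E)^k\le2^8s^5$ at archimedean places. So $\hh(E)\le k^{-1}\log(2^8s^5)$. Since $\langle E\rangle$ is not virtually solvable, a polynomial height gap bounds $k$ by a power of $n$.
\end{proof}

\section{Arithmetic lattices}

\subsection{The adelic norm attached to a point}\label{point}

Let $\Gamma\subset G$ be an irreducible cocompact arithmetic lattice, with trace field $k$ of degree $d$. We use the following standard description (see \cite[Chapter IX]{Mar91}). There is an absolutely simple Lie algebra $\g_k$ over $k$, of dimension $n_0$ say, such that $\g_k\otimes_\Q\R$ is the product of $\Lie(G)$ and a compact Lie algebra. The group $\Gamma$ acts faithfully on $\g_k$ by $k$-automorphisms and preserves a lattice over the ring of integers of $k$. All elements of $\Gamma$ are semisimple, since $\Gamma$ is cocompact.

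As in \cite{FHR22}, a point $x$ now gives an adelic norm on $\g_k$. We use the invariant lattice at the finite places, the Killing form at the compact places, and the inner product defined by $x$ at the non-compact places. Then $\|\gamma\|_v=1$ for all $\gamma\in\Gamma$, except at the non-compact places, where $[k_v:\R]\log\|\gamma\|_v\le m_x(\gamma)$. Exactly $\dim G/n_0$ embeddings $k\to\C$ belong to non-compact places.

\subsection{Proof of Theorem \ref{C}}

The set $F=\{\gamma\in\Gamma: m_x(\gamma)\le\varepsilon\}$ is a symmetric set, and its displacement is at most $n\varepsilon/(n_0d)$. As $3\le n_0\le n$, this is at most $\delta_{n_0}$ whenever $\varepsilon\le d\,\delta_n$.

If $\s(F)=0$, then $\bH^\circ$ is solvable and its commutators are unipotent. The elements of $\Gamma$ are semisimple, so $\langle F\rangle\cap\bH^\circ$ is then abelian.

(a) Let $\varepsilon$ be the bound in the statement, with $c\le1/2000$. Suppose first that the second term of the maximum is the larger one. Then $\varepsilon\le d\,\delta_n$, so $F$ contains no essential element by Proposition \ref{key}. As $\Gamma$ is neat, $\s(F)=0$. The Zariski closure of a neat group is connected, so $\langle F\rangle$ is abelian.

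Otherwise $\varepsilon=c(\log n)^{-3}$ and $d\le n^4$. For $\gamma\in F$, let $f$ be the characteristic polynomial of $\gamma$ on the $\Q$-vector space $\g_k$. Then $f\in\Z[X]$, $\deg f\le n^5$ and $\log\mathcal M(f)\le\varepsilon$. If $c$ is small enough, \eqref{dob} forces $\mathcal M(f)=1$. By Kronecker's theorem $\gamma$ has finite order, so $\gamma=1$.

(b) Take $\varepsilon=d\,\delta_n/(3n^2)$, put $M=M_{n_0}$, and suppose that $d>nM_n$. Proposition \ref{key}(i) applies to $F^{3n^2}$. The space $\s(F)$ is a $k$-rational subquotient of $\g_k$, so it has dimension at most $n$. By Lemma \ref{finite}, the traces of $\langle F\rangle$ on $\s(F)$ are algebraic integers of $k'=k\cap\Q(\zeta_M)$.

Since $[k:k']>n$, every embedding of $k'$ extends to an embedding of $k$ at a compact place. All conjugates of these traces therefore have absolute value at most $n$, and the traces form a finite set. By the non-degeneracy of the trace form, $\langle F\rangle$ has finite image in $\GL(\s(F))$. The Zariski closure of this image contains the inner automorphisms of $\s(F)$. Hence $\s(F)=0$, and $\langle F\rangle$ is virtually abelian. \qed

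\subsection{Proof of Theorem \ref{D}}

Here $n$ is the dimension of the manifold, so $n_0\le n^2$. Every non-trivial element of $\Gamma$ is loxodromic, and elements with a common axis generate a cyclic group. Suppose that $\gamma,\gamma'\in\Gamma$ have different axes and move $x$ by at most $\varepsilon\le1$. We must show that $\varepsilon\ge c'(\log n)^{-3}$ for an absolute constant $c'>0$. Passing to squares, we may assume that $\Gamma$ preserves orientation.

Let $F=\{1,\gamma^{\pm1},\gamma'^{\pm1}\}$. A non-trivial solvable subgroup of $\Gamma$ has a unique axis, which its normalizer preserves. So $\langle F\rangle\cap\Rad\bH$ is trivial, and the semisimple element $\gamma$ is essential. There is one non-compact place, and there $\log\|g\|_v=\operatorname{dist}(x,gx)$. Hence $F$ has displacement at most $2\varepsilon/d$. Proposition \ref{key} gives $d<2/\delta_{n_0}=O(n^9)$.

Let $\ell\in(0,\varepsilon]$ be the translation length of $\gamma$. If $n\le7$, the characteristic polynomial of $\gamma$ on the $\Q$-vector space $\g_k$ has bounded degree and Mahler measure $e^{(n-1)\ell}$, and \eqref{dob} concludes the proof.

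Let $n\ge8$. Over $\Qb$, the Lie algebra $\g_k$ becomes $\mathfrak{so}_{n+1}$, whose automorphism group is $\mathrm O_{n+1}/\{\pm1\}$. Represent $\gamma$ by $\pm A$, and let $f$ be the characteristic polynomial of $A^2$. It does not depend on the sign, nor on the identification with $\mathfrak{so}_{n+1}$. Its formation therefore commutes with field automorphisms, and $f\in k[X]$.

If $\lambda_i$ are the eigenvalues of $A$, the products $\lambda_i\lambda_j$ with $i\neq j$ are eigenvalues of $\gamma$ on $\g_k$, and so are algebraic units. Hence so is $\lambda_i^2=(\lambda_i\lambda_j)(\lambda_i\lambda_l)/(\lambda_j\lambda_l)$, where $i,j,l$ are distinct. At the compact places all roots of $f$ lie on the unit circle. The non-compact place is real, and there the only roots off the circle are $e^{\pm2\ell}$. Thus $N_{k/\Q}f\in\Z[X]$ is monic, of degree $(n+1)d=O(n^{10})$ and Mahler measure $e^{2\ell}$. Again \eqref{dob} concludes the proof. \qed

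\section{Exponential growth}\label{growth}

We now prove Theorem \ref{E}. We specialize to a number field as in \cite{EMO05}, and use heights to select a place as in \cite{Bre08}. In place of ping-pong we use a counting argument, which again requires escape from linear subspaces only. All constants $O(1)$ are absolute.

\subsection{Reduction to a simple Lie algebra over a number field}

The group $\langle F\rangle$ permutes the simple factors of $\s(F)$, of which there are at most $n$. For some factor $\g$ and some $j\le n$, the $j$-th power of our essential element preserves $\g$. Moreover we can arrange that its restriction $\gamma$ has an eigenvalue $\lambda$ which is not a root of unity, or is a non-trivial unipotent. The stabilizer of $\g$ has index at most $n$, so it is generated by its intersection with $F^{2n}$. Let $F_1\subset\Aut\g$ be the image of this intersection. It contains $\gamma$ and acts irreducibly. Put $m=\dim\g$, so that $3\le m\le n^2$.

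Fix a Chevalley basis of $\g$. Let $R\subset\C$ be the $\Qb$-algebra generated by the entries of the elements of $F_1$, the number $\lambda$ (if there is one), the inverse of a non-zero entry of $\gamma-1$, and the inverse of the determinant of a basis of $\End\g$ consisting of words. There is a $\Qb$-homomorphism $R\to\Qb$ which does not send $\lambda$ to a root of unity. Indeed, $\lambda$ is either algebraic, or can be sent to all but finitely many values by Chevalley's theorem.

The image of $F_1$ under this homomorphism generates an infinite irreducible subgroup of $\Aut\g$. The Lie algebra of its Zariski closure is a non-zero invariant subspace of $\operatorname{ad}\g$, so it is all of $\operatorname{ad}\g$. In particular, the image of $\gamma$ is essential.

We rename this image $F$. Thus $F\subset\Aut\g$ is defined over a number field $K$, the closure $\bH$ contains $(\Aut\g)^\circ$, and $\hh(F)\ge m^{-O(1)}$ by Theorem \ref{A}. It suffices to find $L\le m^{O(1)}$ with $|F^{Lj}|\ge2^j$ for all $j$.

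\subsection{The place $v$}

By Lemma \ref{binet}, fix an adelic norm with $r\le3m\,\hh(F)$. Call a number \emph{tame} if its height is at most $m^{O(1)}\hh(F)$. Traces of words of length $m^{O(1)}$ are tame. Tameness is preserved by quotients, and by integer polynomials whose degree, number of variables and logarithmic coefficient size are $m^{O(1)}$. By Cramer's rule, it is also preserved by solving linear systems of size $m^{O(1)}$. We use these operations a bounded number of times.

Choose a basis $(g_i)$ of $\cA=\End\g$ in $F^{m^2}$, and call an element of $\cA$ tame if its coordinates are. The Gram matrix $(\tr g_ig_j)$ has tame entries. Hence the dual basis $(g_i^*)$ and all words of length $m^{O(1)}$ are tame, and so is any product of $m^{O(1)}$ tame elements.

Let $\cB\subset\cA\otimes\cA$ be the algebra spanned by the $g\otimes g$ with $g\in\langle F\rangle$. It has a basis $(s\otimes s)_{s\in S}$ with $S\subset F^{m^4}$ and $|S|\le m^4$. The space
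\[
\mathfrak l=\{X\in\cA: X\otimes1+1\otimes X\in\cB\}
\]
has a tame basis $(X_k)$. Differentiating $g\otimes g$ along $\bH$ shows that $\mathfrak l\supset\operatorname{ad}\g$, so $\mathfrak l$ generates $\cA$ by Burnside's theorem. Thus $\cA$ has a basis $(Y_j)$ consisting of products of at most $m^2$ of the $X_k$.

Let $Z$ be the set consisting of the following $m^{O(1)}$ tame numbers:
\begin{itemize}
\item the coordinates of the $g_i^*$ and the $X_k$ in the basis $(g_i)$;
\item the coordinates of the $g_i$ in the basis $(Y_j)$;
\item the coordinates of the $g_i\otimes g_i$ and the $(X_k\otimes1+1\otimes X_k)(g_i\otimes g_i)$ in the basis $(s\otimes s)$.
\end{itemize}
Put $t_v=r_v+\sum_{z\in Z}\log^+|z|_v$, increased by $1$ if $v$ is archimedean. Then $\int t_v\le m^{O(1)}\int\log R_v(F)$. So there is a place $v$ with
\[
0<t_v\le m^{O(1)}\log R_v(F).
\]
We fix this place, put $t=t_v$, and write $A\prec B$ for $A\le\exp(m^{O(1)}t)B$.

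\subsection{The element $a$ and balanced vectors}

By \S\ref{bochi}, applied to a power of $F$, there is a word $a$ of length $m^{O(1)}$ with an eigenvalue of absolute value at least $e^t$. Enlarge $K$ to contain its eigenvalues. Since $\det a=\pm1$, there are consecutive absolute values $\theta_-<\theta_+$ of eigenvalues with $\theta_+/\theta_-\ge e^{t/m}$.

Let $P$ be the spectral projector of $a$ for the eigenvalues of absolute value at least $\theta_+$, and let $Q=1-P$. The product bounds in the proof of Lemma \ref{proj} hold for any splitting of the spectrum, and give $\|P\|\prec1$. For $y\neq0$, put
\[
\varphi(y)=\log\big(\|Py\|/\|Qy\|\big)\in[-\infty,\infty].
\]

\begin{lemma}\label{balanced}
There is $T\le m^{O(1)}t$ such that for every $y\ne0$, some $s\in S$ satisfies $|\varphi(sy)|\le T$.
\end{lemma}

\begin{proof}
Rescale the norm so that $\|y\|=1$, and put $\eta=\max_{s\in S}\|Psy\|\,\|Qsy\|$. Both factors are $\prec1$, so it suffices to prove that $1\prec\eta$.

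Let $z=g_iy$ and $X=X_k$. Apply the elements in the third item above to $y\otimes y$, and then apply $P\otimes Q$. In the tensor product norm we get
\[
\|Pz\otimes Qz\|\prec\eta,\qquad\|PXz\otimes Qz+Pz\otimes QXz\|\prec\eta .
\]
As $1\prec\|z\|$, we have $1\prec\|Pz\|$ or $1\prec\|Qz\|$. By symmetry, assume the former. The first estimate gives $\|Qz\|\prec\eta$, and the second then gives $\|QXz\|\prec\eta$. Since $[P,X]=XQ-QX$, we obtain $\|[P,X]g_iy\|\prec\eta$ for all $i$.

Any endomorphism $E$ equals $\sum_i\tr(Eg_i^*)g_i$, with coefficients $\prec\|E\|$. Any vector $u$ equals $Ey$ for some $E$ with $\|E\|=\|u\|$. Hence $\|[P,X_k]\|\prec\eta$ for all $k$. By the Leibniz rule the same bound holds for the $Y_j$, and so for the $g_i$. Thus $\|[P,E]\|\prec\eta\|E\|$ for every $E$. Taking $E=PEQ\ne0$, for which $[P,E]=E$, we get $1\prec\eta$.
\end{proof}

\subsection{Counting}

For $j\ge1$ we have $\|a^jQ\|\prec\kappa_j\theta_-^j$ and $\|a^{-j}P\|\prec\kappa_j\theta_+^{-j}$, where $\kappa_j=1$ if $v$ is finite and $\kappa_j=j^m$ otherwise. In the first case this follows from the Cayley--Hamilton theorem on the images of $Q$ and $P$. In the second, triangularize on these images in an orthonormal basis and expand the power, noting that a product with $m$ strictly triangular factors vanishes. So whenever $\varphi(y)$ is finite,
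\[
\varphi(a^jy)-\varphi(y)\ge jt/m-m^{O(1)}t\,(1+\log j).
\]
There is thus an integer $J\le m^{O(1)}$ such that this difference exceeds $2T$ for all $j\ge J$. Call $y$ \emph{balanced} if $|\varphi(y)|\le T$. For any $y'\neq0$, at most one integer $i$ makes $a^{-iJ}y'$ balanced.

For each $y\ne0$, use Lemma \ref{balanced} to choose $s(y)\in S$ with $s(y)y$ balanced. Define the \emph{successors} of $y$ to be the vectors
\[
a^{iJ}s(y)y,\qquad1\le i\le2|S|.
\]
A successor determines its exponent $i$. So $y$ has $2|S|$ distinct successors, while each vector is a successor of at most $|S|$ vectors. Passing to successors therefore at least doubles the size of any finite set of non-zero vectors. Each successor is obtained by applying a word of length at most $L$, for some $L\le m^{O(1)}$. Hence $|F^{Lj}|\ge2^j$ for all $j$, which proves Theorem \ref{E}. \qed

\begin{thebibliography}{EMO05}

\bibitem[Bel14]{Bel14} M. Belolipetsky, \emph{Hyperbolic orbifolds of small volume}, Proceedings of the ICM, Seoul, 2014; arXiv:1402.5394.

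\bibitem[Bre08]{Bre08} E. Breuillard, \emph{A strong Tits alternative}, arXiv:0804.1395.

\bibitem[Bre11]{Bre11} E. Breuillard, \emph{A height gap theorem for finite subsets of $\GL_d(\Qb)$ and nonamenable subgroups}, Ann. of Math. (2) 174 (2011).

\bibitem[Bre21]{Bre21} E. Breuillard, \emph{On the joint spectral radius}, arXiv:2103.09089.

\bibitem[CHL21]{CHL21} L. Chen, S. Hurtado and H. Lee, \emph{A height gap in $\GL_d(\Qb)$ and almost laws}, arXiv:2110.15404.

\bibitem[Dob79]{Dob79} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979).

\bibitem[Dub98]{Dub98} A. Dubickas, \emph{On algebraic numbers close to $1$}, Bull. Austral. Math. Soc. 58 (1998).

\bibitem[EMO05]{EMO05} A. Eskin, S. Mozes and H. Oh, \emph{On uniform exponential growth for linear groups}, Invent. Math. 160 (2005).

\bibitem[FHR22]{FHR22} M. Fr\c{a}czyk, S. Hurtado and J. Raimbault, \emph{Topological complexity of arithmetic locally symmetric spaces}, arXiv:2202.13619.

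\bibitem[FP22]{FP22} M. Fr\c{a}czyk and L. Pham, \emph{Bottom of the length spectrum of arithmetic orbifolds}, arXiv:2207.02332.

\bibitem[GH01]{GH01} R. Grigorchuk and P. de la Harpe, \emph{Limit behaviour of exponential growth rates for finitely generated groups}, Monogr. Enseign. Math. 38 (2001).

\bibitem[Mar91]{Mar91} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[MW94]{MW94} M. Mignotte and M. Waldschmidt, \emph{On algebraic numbers of small height: linear forms in one logarithm}, J. Number Theory 47 (1994).

\bibitem[PT20]{PT20} L. Pham and F. Thilmany, \emph{Arithmetic groups and the Lehmer conjecture}, arXiv:2005.13726.

\bibitem[RS60]{RS60} G.-C. Rota and G. Strang, \emph{A note on the joint spectral radius}, Indag. Math. 22 (1960).

\end{thebibliography}

\end{document}
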